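# Approximating Edge Clique Cover and Boolean Rank: An Exponential Gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** If the edges of a graph can be covered by $k$ cliques, then merging twin vertices yields a cover by $4^k$ cliques in polynomial time. The same idea factors a matrix of Boolean rank $k$ with inner dimension $2^k$. No efficient algorithm is known whose guarantee is subexponential in $k$.

We show that an exponential loss is unavoidable. There is a constant $\delta>0$ such that neither problem can be approximated within a factor $2^{k^\delta}$ in quasi-polynomial time, unless NP has quasi-polynomial algorithms. Under the same assumption, given the truth table of a total two-party function on $m$-bit inputs, one cannot tell nondeterministic communication complexity at most $\log m$ from at least $m^\delta$. We also prove that the edge clique cover number of an $N$-vertex graph cannot be approximated within $N^{2-\varepsilon}$ unless P = NP. This exponent is optimal.

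## 1 Introduction

The *edge clique cover number* $\operatorname{ecc}(G)$ is the least number of cliques that together contain all edges of $G$. It is also the size of a smallest universe over which $G$ is an intersection graph [11]. Its bipartite counterpart is the *Boolean rank* $\operatorname{br}(M)$ of a 0/1 matrix, the least number of all-ones submatrices that cover the ones of $M$. Computing the Boolean rank is the Biclique Cover problem, and $\log\operatorname{br}(M)$ is the nondeterministic communication complexity of $M$. Parnas [21] surveys these connections. Both quantities are NP-hard to compute [20].

Suppose that $\operatorname{ecc}(G)\le k$. Non-isolated vertices that lie in the same cliques of an optimal cover have equal closed neighborhoods, so there are fewer than $2^k$ classes of such twins. This gives the kernel of Gramm et al. [14]. It also gives an approximation algorithm: the classes and the unions of two adjacent classes form a cover by at most $4^k$ cliques.

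For exact computation, little more can be done. There is no polynomial kernel unless NP ⊆ coNP/poly [9]. Cygan, Pilipczuk and Pilipczuk [10] proved NP-hardness for $k$ logarithmic in the size of the graph, and Chandran, Issac and Karrenbauer [7] did the same for Biclique Cover. These reductions separate $k$ from $k+1$.

Approximation is less well understood. Lund and Yannakakis [19] excluded a ratio $N^{c}$ for some $c>0$, where $N$ is the number of vertices. For Biclique Cover, Chalermsook et al. [5] reached the ratio $N^{1-\varepsilon}$, which also rules out finding covers of size polynomial in the optimum. We know of no published bound that rules out covers of size $2^{k^{o(1)}}$. The question is captured by the following problem, where $\delta>0$ is fixed.

> **$\delta$-Gap Edge Clique Cover**
> **Instance:** A graph $G$ and an integer $k$ such that either $\operatorname{ecc}(G)\le k$ or $\operatorname{ecc}(G)>k\cdot 2^{k^\delta}$.
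> **Question:** Is $\operatorname{ecc}(G)\le k$?

We define $\delta$-Gap Boolean Rank in the same way.

**Our work.** We prove that both gap problems are hard for some $\delta>0$. Theorem 3 maps a formula of length $n$, in deterministic quasi-polynomial time, to a graph whose edge clique cover number is $(\log n)^{O(1)}$ if the formula is satisfiable and at least $n$ otherwise. Thus merging twins is optimal up to the power of $k$ in the exponent. Corollary 1 extends the bound to doubly exponential parameterized algorithms, to preprocessing, and to communication complexity. A separate short argument gives the optimal inapproximability ratio $N^{2-\varepsilon}$ for Edge Clique Cover (Theorem 1).

A natural starting point is graph coloring, since a coloring covers the *vertices* of the complement by cliques. There are two obstacles. The first is that we must cover the *edges* of the complement as well. In the conflict graph of a proof system with $K$ queries [13], two vertices are nonadjacent if they avoid $K$ possible conflicts, and the direct cover of these pairs has size $2^{\Theta(K)}$. This is as large as the gap we hope to create. Our main new tool is a *halving* operation. It halves the number of kinds of conflict, nearly preserves the independence ratio, and multiplies the cost of a fractional cover by a constant. After $\log K$ rounds that cost is only polynomial in $K$.

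The second obstacle is size. Huang [15] proved an exponential gap for coloring with a constant number of colors, and Fei, Minzer and Wang [12] recently separated three colors from any constant. But our problems are polynomial-time solvable for constant $k$, and we need a reduction whose size is singly exponential in the number of colors. Huang's reduction is doubly exponential. Like Huang, we use the direct-sum test of Chan [6] and the label padding of Khot [16]. We take more summands and analyze the test by comparing arithmetic and geometric means. With this analysis, a Label Cover instance with polynomially small error suffices for exponentially small soundness.

**Organization of the paper.** Section 2 collects definitions and two analytic lemmata. Section 3 proves the bound in terms of the number of vertices. Section 4 develops the halving operation, and Section 5 constructs the instances to which it is applied. The two are combined in Section 6. Section 7 lists open questions.

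## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$ and $t_+=\max(t,0)$, and $\log$ is the binary logarithm. QP is the class of problems solvable in time $2^{(\log n)^{O(1)}}$.

### 2.1 Graphs and covers

Graphs are finite and simple. We write $\omega(G)$ and $\chi(G)$ for the clique number and the chromatic number. The *independence ratio* $\iota(G)$ is the largest fraction of $V(G)$ occupied by an independent set. Let $M_G$ be the adjacency matrix of $G$ with ones on the diagonal.

**Proposition 1.** *If $G$ has no isolated vertices, then $|V(G)|/\omega(G)\le\operatorname{br}(M_G)\le\operatorname{ecc}(G)$.*

*Proof.* The vertices whose diagonal entries lie in a given all-ones submatrix form a clique, which gives the first inequality. For the second, take the submatrix $C\times C$ for each clique $C$ of an edge clique cover. ∎

### 2.2 Label Cover

A *Label Cover instance* consists of a bipartite multigraph with sides $U,V$, alphabets $\Sigma_U,\Sigma_V$, and a map $\pi_e\colon\Sigma_U\to\Sigma_V$ for each edge $e$. Labels $a\in\Sigma_U$ and $\ell\in\Sigma_V$ *satisfy* $e$ if $\pi_e(a)=\ell$.

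In the *$t$-fold game*, $t$ edges are drawn uniformly and independently. One prover sees their endpoints in $U$ and another sees their endpoints in $V$. Each returns $t$ labels, and they win if all $t$ edges are satisfied. Randomness, shared or private, does not increase their best winning probability. The PCP theorem [2, 3] and Raz's parallel repetition theorem [22] give the following.

**Proposition 2.** *Given a 3-CNF formula of length $n$ and $\sigma\in(0,1/2]$, one can construct in time $n^{O(\log(1/\sigma))}$ a Label Cover instance with alphabets of size $(1/\sigma)^{O(1)}$ and the following properties. If the formula is satisfiable, some labeling of the vertices satisfies all edges. Otherwise, for every $t\ge1$, the $t$-fold game is won with probability at most $\sigma^t$.*

The bound holds for all $t$ because the instance is itself an $O(\log(1/\sigma))$-fold repetition of a game with constant alphabets and constant gap.

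### 2.3 Lemmata

The cube $\{0,1\}^r$ carries the uniform measure $\mu$. For a real function $f$ on it, let $\partial_if(x)=\frac12\big(f(x^{i\to0})-f(x^{i\to1})\big)$. Let $\mathsf N_\eta f(x)$ be the expected value of $f$ after each bit of $x$ is flipped independently with probability $\eta$. The first lemma is a standard semigroup estimate (cf. [4]).

**Lemma 1.** *Let $f\colon\{0,1\}^r\to[-1,1]$.*

*(a) For $0<\eta\le1/2$ and every $x$, we have $\sum_i(\partial_i\mathsf N_\eta f(x))^2\le1/(2\eta)$.*

*(b) If $\mathbb Ef=0$, then $f(x)=\sum_i(-1)^{x_i}h_i(x)$, where $h_i$ does not depend on $x_i$ and $\sum_ih_i(x)^2\le4$ for every $x$.*

*Proof.* Write $f(x)=p(\xi)$, where $\xi_i=(-1)^{x_i}$ and $p$ is multilinear. For $0\le\rho<1$, let $X$ have independent $\pm1$ coordinates and mean $\rho\xi$. The variables $(X_i-\rho\xi_i)/\sqrt{1-\rho^2}$ are orthonormal. Their inner products with $p(X)$ are the coordinates of $\sqrt{1-\rho^2}\,\nabla p(\rho\xi)$. By Bessel's inequality,
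$$\|\nabla p(\rho\xi)\|_2^2\le1/(1-\rho^2).$$
For (a), put $\rho=1-2\eta$. Then $\mathsf N_\eta f(x)=p(\rho\xi)$ and $1-\rho^2\ge2\eta$. For (b), put $(h_i(x))_i=\int_0^1\nabla p(\rho\xi)\,d\rho$. The identity follows from $p(0)=0$, and this vector has norm at most $\int_0^1(1-\rho^2)^{-1/2}d\rho=\pi/2\le2$. ∎

For $A\subseteq\{0,1\}^r$ and $x\in A$, let $b_A(x)$ count the neighbors of $x$ outside $A$. For $x\notin A$ put $b_A(x)=0$.

**Proposition 3** (Talagrand [23])**.** *Every $A\subseteq\{0,1\}^r$ satisfies $\mathbb E\sqrt{b_A}\ge\sqrt2\,\mu(A)(1-\mu(A))$.*

For a positive function $f$, let $\Delta(f)=\mathbb Ef-\exp(\mathbb E\ln f)\ge0$ be the difference between its arithmetic and geometric means. We bound this difference by the one-sided gradient
$$\nabla^+f(x)=\Big(\sum_i\big(f(x)-f(x\oplus e_i)\big)_+^2\Big)^{1/2}.$$

**Lemma 2.** *Let $K\ge2$ and $r\le2^K$. If $f\colon\{0,1\}^r\to(0,\infty)$ satisfies $\max f\le3^K\min f$, then*
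$$\Delta(f)\le8K\,\mathbb E\big[(\nabla^+f)^2/f\big]\qquad\text{and}\qquad\Delta(f)\le16K^2\,\mathbb E[\nabla^+f].$$

*Proof.* Scale $f$ so that $\mathbb Ef=1$. Then $f\ge e^{-2K}$. We claim that $t-1-\ln t\le8K(\sqrt t-1)^2$ for $t\ge e^{-2K}$. If $t<1/4$, the left side is at most $2K$ and the right side is at least $2K$. If $s=\sqrt t\ge1/2$, the left side equals $(s-1)^2+2(s-1-\ln s)$, which is at most $5(s-1)^2$ because $\ln s\ge1-1/s$. Hence
$$\Delta(f)\le-\mathbb E\ln f=\mathbb E[f-1-\ln f]\le8K\,\mathbb E(\sqrt f-1)^2.$$

The Poincaré inequality on the cube states that $\operatorname{Var}(g)\le\sum_i\mathbb E(\partial_ig)^2=\frac12\mathbb E(\nabla^+g)^2$. Since $\mathbb E\sqrt f\le1$, it gives
$$\mathbb E(\sqrt f-1)^2=2-2\,\mathbb E\sqrt f\le2\operatorname{Var}(\sqrt f)\le\mathbb E(\nabla^+\sqrt f)^2\le\mathbb E\big[(\nabla^+f)^2/f\big].$$
This proves the first bound.

For the second, let $A_s=\{x:f(x)>s\}$, and let $x,x'$ be independent uniform points. By Proposition 3,
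$$\mathbb E(\sqrt f-1)^2\le\mathbb E|f-1|\le\mathbb E|f(x)-f(x')|=2\int\mu(A_s)(1-\mu(A_s))\,ds\le2\,\mathbb E\int\sqrt{b_{A_s}(x)}\,ds.$$
Fix $x$ and sort the numbers $(f(x)-f(x\oplus e_i))_+$ as $c_1\ge\dots\ge c_r$. The last integral equals $\sum_ic_i(\sqrt i-\sqrt{i-1})\le\sum_ic_i/\sqrt i$. As $\sum_{i\le r}1/i\le K^2$, Cauchy–Schwarz bounds this by $K\,\nabla^+f(x)$. ∎

## 3 A lower bound in terms of the number of vertices

We begin with the simpler of our two reductions. It uses lexicographic powers, as Chalermsook et al. [5] do, and then squares the gap by joining two copies of the resulting graph. We rely on Zuckerman's theorem [24]: for each $\gamma>0$, no polynomial-time algorithm distinguishes $n$-vertex graphs with $\chi\le n^\gamma$ from those with $\chi\ge n^{1-\gamma}$, unless P = NP.

**Theorem 1.** *Let $\varepsilon>0$. Unless P = NP, no polynomial-time algorithm distinguishes $N$-vertex graphs with $\operatorname{ecc}\le N^\varepsilon$ from those with $\operatorname{ecc}\ge N^{2-\varepsilon}$.*

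*Proof.* Fix an integer $r>4/\varepsilon$, and let $G$ have $n$ vertices, with $n$ large. Define $H_0$ on $V(G)^r$ as follows. Two distinct tuples are adjacent if, at the first position where they differ, their entries are nonadjacent in $G$. Let $H$ consist of two copies of $H_0$ and all edges between them, so that $N=2n^r$.

Suppose that $\chi(G)\le n^{1/r}$, and color every tuple coordinatewise. There are at most $n$ color vectors, and the tuples with a given color vector form a clique of $H_0$. Thus $n^2$ cliques cover the edges between the copies.

Now let $xy$ be an edge of $H_0$ whose ends first differ at position $p$. Let $A$ consist of the tuples with the color vector of $x$ and with $p$-th entry $x_p$, and define $B$ likewise from $y$. A tuple of $A$ and a tuple of $B$ first differ either at $p$ or at an earlier position, where their entries have equal colors. In both cases they are adjacent, so $A\cup B$ is a clique. There are at most $rn^4$ such cliques. Therefore $\operatorname{ecc}(H)\le3rn^4\le N^\varepsilon$.

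Suppose instead that $\chi(G)\ge n^{1-1/r}$. The fractional chromatic number of $G$ is at least $\chi(G)/(1+\ln n)$ [18]. By duality, there are nonnegative vertex weights of total at least $n^{1-2/r}$ under which every independent set weighs at most one. Give each tuple $x$ the product $w(x)$ of the weights of its entries. The first entries of a clique of $H_0$ form an independent set of $G$, so by induction on $r$ every clique of $H_0$ weighs at most one.

Give an edge $xy$ between the copies the weight $w(x)w(y)$. A clique of $H$ covers weight at most one, while the total weight is at least $n^{2r-4}\ge N^{2-\varepsilon}$. ∎

The number of cliques used above includes a polynomial in $n$, and taking powers does not change the ratio between the logarithms of the two chromatic bounds. An exponential gap requires a different construction.

## 4 From term lists to clique covers

**Definition 1.** A *term list of width $K$* is a nonempty list of conjunctions of $K$ literals each. The $j$-th literal of every term uses a variable from a set $X_j$, and the sets $X_1,\dots,X_K$ are disjoint. The *value* of the list is the largest fraction of its terms satisfied by one assignment. The list is *$c$-coverable* if there are $c$ assignments such that each term is satisfied by at least one of them.

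A term list defines $K$ graphs on its terms. In the $j$-th graph, two terms are adjacent when their $j$-th literals are complementary. The non-edges of each graph are easy to cover, but those of the union are not. We therefore merge the graphs in pairs until one remains.

### 4.1 The halving operation

Let $\Gamma_1,\dots,\Gamma_{2r}$ be graphs on a set $Y$ whose size is a power of two. Identify $Y$ with a finite field. Put $S=Y^5$ and $T=Y^4$, and define $\psi\colon S\times T\to Y$ by
$$\psi(s,t)=s_0+s_1t_1+s_2t_2+s_3t_3+s_4t_4.$$
*Halving* produces graphs $\Gamma'_1,\dots,\Gamma'_r$ on $S\times T$. The edges of $\Gamma'_i$ are exactly the following:

- $(s,t)$ and $(s,t')$ are adjacent if their images under $\psi$ are adjacent in $\Gamma_{2i-1}$;
- $(s,t)$ and $(s',t)$ are adjacent if their images under $\psi$ are adjacent in $\Gamma_{2i}$.

Let $\Gamma$ and $\Gamma'$ be the unions of the old and the new graphs. The map $\psi$ is a homomorphism from $\Gamma'$ to $\Gamma$, so a proper coloring of $\Gamma$ pulls back to one of $\Gamma'$.

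Although $\Gamma'$ is sparse, its independence ratio is hardly larger than that of $\Gamma$. The reason is that the inner product is a two-source extractor [8].

**Lemma 3.** $\iota(\Gamma')\le\iota(\Gamma)+1/|Y|$.

*Proof.* Let $(s,t)$ be uniform. We first show that for all $S_0\subseteq S$, $T_0\subseteq T$ and $y\in Y$,
$$\Pr[s\in S_0,\ t\in T_0,\ \psi(s,t)=y]\le\frac{\Pr[s\in S_0]\Pr[t\in T_0]}{|Y|}+\frac1{|Y|^2}.\tag{1}$$
The indicator of $\psi=y$ is the average of $\zeta(\psi-y)$ over the additive characters $\zeta$ of $Y$. The trivial character contributes the first term of (1). For nontrivial $\zeta$ and fixed $s_0$, the $\pm1$ matrix $(\zeta(\psi(s,t)))$ has order $|Y|^4$ and orthogonal rows, hence operator norm $|Y|^2$. Thus $|\mathbb E[1_{S_0}(s)1_{T_0}(t)\zeta(\psi(s,t))]|\le|Y|^{-2}$, and (1) follows.

Let $I$ be independent in $\Gamma'$. For $s\in S$ let $I_s$ be the image under $\psi$ of the members of $I$ with first coordinate $s$. Define $J_t$ likewise for the second coordinate. Then $I_s$ is independent in every odd-numbered graph and $J_t$ in every even-numbered one. So $I_s\cap J_t$ is independent in $\Gamma$.

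Every $(s,t)\in I$ satisfies $\psi(s,t)\in I_s\cap J_t$. Apply (1) with $S_0=\{s:y\in I_s\}$ and $T_0=\{t:y\in J_t\}$, and sum over $y$:
$$\Pr[(s,t)\in I]\le\frac{\mathbb E|I_s\cap J_t|}{|Y|}+\frac1{|Y|}\le\iota(\Gamma)+\frac1{|Y|}.\qquad∎$$

### 4.2 Covering the non-edges

Two vertices of the same color will be covered by their color class. The next definition measures the cost of the remaining non-edges.

**Definition 2.** A pair $(A,B)$ of vertex sets, not necessarily disjoint, is *free* if no vertex of $A$ is adjacent to a vertex of $B$. A vertex-colored graph is *$p$-separable* if there is a distribution on free pairs such that $\Pr[y\in A,\ y'\in B]\ge p$ whenever $y$ and $y'$ are nonadjacent and have different colors.

**Lemma 4.** *Fix a coloring of $Y$, and give $(s,t)$ the color of $\psi(s,t)$. If $\Gamma_{2i-1}$ and $\Gamma_{2i}$ are $p$-separable and $p\le1/4$, then $\Gamma'_i$ is $(p/12)$-separable.*

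*Proof.* Independently choose uniform subsets $S_0\subseteq S$ and $T_0\subseteq T$, and free pairs $(A_1,B_1)$ and $(A_2,B_2)$ from the distributions for $\Gamma_{2i-1}$ and $\Gamma_{2i}$. Output one of the following three pairs uniformly at random:

1. $A=S_0\times T_0$ and $B=(S\setminus S_0)\times(T\setminus T_0)$.
2. $A=\{(s,t):t\in T_0,\ \psi(s,t)\in A_1\}$ and $B=\{(s,t):t\notin T_0,\ \psi(s,t)\in B_1\}$.
3. $A=\{(s,t):s\in S_0,\ \psi(s,t)\in A_2\}$ and $B=\{(s,t):s\notin S_0,\ \psi(s,t)\in B_2\}$.

The first pair is free because adjacent vertices share a coordinate. The second is free because an edge whose ends have different second coordinates maps to an edge of $\Gamma_{2i-1}$. The third is symmetric.

Let $(s,t)$ and $(s',t')$ be nonadjacent and differently colored. If $s\ne s'$ and $t\ne t'$, the first pair captures them with probability $1/16$. If $s=s'$, then $t\ne t'$, and their images are differently colored and nonadjacent in $\Gamma_{2i-1}$. The second pair then captures them with probability at least $p/4$. The case $t=t'$ is symmetric. The overall probability is at least $\frac13\min(1/16,p/4)=p/12$. ∎

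### 4.3 The transformation

We can now iterate the operation.

**Lemma 5.** *Let $K\ge2$ be a power of two, and let $L\ge K$ be an integer. Given a term list of width $K$ with at most $2^L$ terms, one can construct in time $2^{O(K^4L)}$ a graph $H$ without isolated vertices such that:*

*(a) if the list is $c$-coverable, then $\operatorname{ecc}(H)\le9c^2K^8L$;*

*(b) if the list has value $v$, then $\omega(H)\le(2v+K2^{-K})\,|V(H)|$.*

*Proof.* Repeat the terms cyclically to obtain a list $Y$ of length $2^L$. This preserves $c$-coverability and at most doubles the value. Let $\Gamma_j$ join the members of $Y$ whose $j$-th literals are complementary. The sets $X_j$ are disjoint, so an independent set of $\bigcup_j\Gamma_j$ is satisfied by a single assignment. The union therefore has independence ratio at most $2v$.

Apply halving $\log K$ times. One graph $\Gamma^*$ remains, on a set $Y^*$ with $\log|Y^*|=9^{\log K}L\le K^4L$. Let $H$ be its complement. The fibers of the last map $\psi$ are cliques of $H$ with more than one vertex, so $H$ has no isolated vertices. Part (b) follows from Lemma 3.

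For (a), color each term by one of the $c$ assignments that satisfies it. This coloring is proper in $\bigcup_j\Gamma_j$, so it pulls back to a proper $c$-coloring of $\Gamma^*$. Each $\Gamma_j$ is $\frac14$-separable: choose a uniform assignment, and let $A=B$ consist of the terms whose $j$-th literal is true. By Lemma 4, the graph $\Gamma^*$ is $p$-separable for $p=\frac14\cdot12^{-\log K}\ge1/(4K^4)$.

Sample $8K^8L$ free pairs independently. A given ordered pair of nonadjacent, differently colored vertices is missed by all of them with probability at most $e^{-2K^4L}<|Y^*|^{-2}$. So some choice of $8K^8L$ free pairs misses none.

For each chosen $(A,B)$ and all color classes $C,C'$, the set $(A\cap C)\cup(B\cap C')$ is independent in $\Gamma^*$ and hence a clique of $H$. These cliques and the $c$ color classes cover all edges of $H$. ∎

## 5 Hard term lists of singly exponential size

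The bound in Lemma 5(a) is proportional to $L$. We therefore need hard term lists with only $2^{K^{O(1)}}$ terms. Throughout this section, $K$ is a sufficiently large power of two and $\varphi$ is a 3-CNF formula of length at most $2^K$.

### 5.1 The construction

Set
$$m=K^{12},\qquad\eta=\frac1{4K^2m},\qquad R=\frac K\eta,\qquad\tau=K^{-7},\qquad\kappa=\frac{\eta\tau^6}{4K},\qquad\sigma=\frac\kappa{4m}.$$
Apply Proposition 2 to $\varphi$ and $\sigma$. *Pad* the instance by replacing each alphabet with its product with $[R]$, letting the maps $\pi_e$ preserve the second component. From now on $\Sigma_U$ and $\Sigma_V$ denote the padded alphabets, which have size $K^{O(1)}$. The bound $\sigma^t$ on the $t$-fold game remains valid, since provers can discard the second components.

Let $d=1+\log K$, and fix distinct nonzero vectors $w_1,\dots,w_K\in\mathbb F_2^d$. For each $g\in[K]$, fix a linear bijection $\Phi_g\colon\mathbb F_2\times\mathbb F_2^{d-1}\to\mathbb F_2^d$ with $\langle w_g,\Phi_g(x,z)\rangle=x$.

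There are $Km$ *blocks*, divided into $K$ *groups* of size $m$. For each block $\beta$, say in group $g$, choose independently and uniformly:

- an edge $u_\beta v_\beta$, whose map we denote by $\pi_\beta$;
- a string $x_\beta\in\mathbb F_2^{\Sigma_V}$;
- a vector $z_{\beta,a}\in\mathbb F_2^{d-1}$ for each $a\in\Sigma_U$.

Put $\theta_{\beta,a}=\Phi_g\big(x_\beta(\pi_\beta(a)),z_{\beta,a}\big)$. For $j\in[K]$, the *query* $q_j$ lists one vertex and one string for each block:
$$q_j(\beta)=\begin{cases}(v_\beta,\ x_\beta)&\text{if $\beta$ is in group $j$,}\\ \big(u_\beta,\ (\langle w_j,\theta_{\beta,a}\rangle)_{a\in\Sigma_U}\big)&\text{otherwise.}\end{cases}$$
Finally, obtain $\tilde q_1,\dots,\tilde q_K$ by flipping every bit of every string independently with probability $\eta$. This is Chan's test [6] with $m$ summands in each group.

Only $0$ and $w_g$ are orthogonal to all of $w_g^\perp$. So for $j\ne g$ the linear form $z\mapsto\langle w_j,\Phi_g(0,z)\rangle$ is nonzero, which gives the following.

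**Observation 1.** *Let $\beta$ be in group $g\ne j$. For every fixed edge $u_\beta v_\beta$ and string $x_\beta$, the bits $\langle w_j,\theta_{\beta,a}\rangle$, $a\in\Sigma_U$, are independent and uniform.*

A *table* $F_j$ assigns $\pm1$ to every list with the format of $q_j$. It is *folded* if complementing the string in any one block changes its sign. A folded table is freely specified by its values on the lists in which every string starts with $0$. We take these values as the variables $X_j$. Assignments then correspond to $K$-tuples of folded tables, and each condition $F_j(q)=1$ is a literal.

The bits of a string fall into bundles of $R$, one bundle for each unpadded label. Call an outcome of the experiment *good* if at most $2\eta R=2K$ bits are flipped in each bundle of each string. By the Chernoff bound, a given bundle fails with probability at most $e^{-K/3}$. There are $K^{O(1)}$ bundles, so an outcome is good with probability at least $1/2$.

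As $1/\eta$ is an integer, the experiment can be realized on a uniform sample space of size $2^{K^{O(1)}}$. The term list $\mathcal T$ contains, for each good outcome, the term
$$\big(F_1(\tilde q_1)=1\big)\wedge\dots\wedge\big(F_K(\tilde q_K)=1\big).$$

### 5.2 Satisfiable formulas

As in [15, 16], the padding allows honest assignments to avoid the noise.

**Lemma 6.** *If $\varphi$ is satisfiable, then $\mathcal T$ is $8K^{16}$-coverable.*

*Proof.* Let $\lambda$ be an unpadded labeling that satisfies all edges. For $\rho\in[R]$ and $\theta\in\mathbb F_2^d$, define folded tables as follows. If $q$ has vertex $o_\beta$ and string $s_\beta$ in block $\beta$, put
$$F_j(q)=(-1)^{\langle w_j,\theta\rangle+\sum_\beta s_\beta(\lambda(o_\beta),\rho)}.$$
This gives $R\cdot2^d=8K^{16}$ assignments.

Fix a good outcome. Its queries contain $K^2m$ strings. In each string, the bit $(\lambda(o_\beta),\rho)$ was flipped for at most $2\eta R$ values of $\rho$. Since $K^2m\cdot2\eta R=R/2$, there is a $\rho$ for which none of these bits was flipped.

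Put $a_\beta=(\lambda(u_\beta),\rho)$. The bit that $F_j$ reads in block $\beta$ is $\langle w_j,\theta_{\beta,a_\beta}\rangle$. Outside group $j$ this holds by definition. Inside group $j$ it holds because $\pi_\beta(a_\beta)=(\lambda(v_\beta),\rho)$. Thus the assignment given by $\rho$ and $\theta=\sum_\beta\theta_{\beta,a_\beta}$ satisfies the term. ∎

### 5.3 Unsatisfiable formulas

We examine the answers one at a time, reweighting the experiment in favor of outcomes on which the earlier answers are positive. If the next answer were still biased, then many blocks would contain a label that is influential both for this table and for an earlier one. Parallel repetition makes that event so unlikely that it stays rare after the reweighting.

**Lemma 7.** *If $\varphi$ is unsatisfiable, then $\mathcal T$ has value at most $2(5/6)^K$.*

*Proof.* Fix folded tables $F_1,\dots,F_K$. Let $f_j=\mathsf N_\eta F_j$, where the noise acts on all string bits and leaves the vertices fixed. Then $f_j$ is folded and takes values in $[-1,1]$. Put $P_j=1+f_j(q_j)/2\in[1/2,3/2]$. The noise is independent between queries, so
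$$\mathbb E\prod_jP_j=\mathbb E\prod_j\big(1+F_j(\tilde q_j)/2\big)\ge(3/2)^K\Pr[F_j(\tilde q_j)=1\text{ for all }j].\tag{2}$$

Fix $g\in[K]$. Let $Q=\prod_{j<g}P_j$ and $\mathbb E^*[X]=\mathbb E[QX]/\mathbb E[Q]$. We will prove that
$$\mathbb E^*[f_g(q_g)]\le1/2.\tag{3}$$
This says that $\mathbb E[QP_g]\le\frac54\mathbb E[Q]$, so by induction $\mathbb E\prod_jP_j\le(5/4)^K$. The probability in (2) is then at most $(5/6)^K$. Conditioning on a good outcome at most doubles it, which proves the lemma.

For the rest of the proof, $\beta$ ranges over group $g$, $j$ over $[g-1]$, and $\ell$ over $\Sigma_V$. Let $D_{j,\beta,a}=|\partial_{\beta,a}f_j(q_j)|$, where the derivative is taken in bit $a$ of block $\beta$. Define
$$I_{j,\beta,\ell}=\sum_{a\in\pi_\beta^{-1}(\ell)}D_{j,\beta,a}^2,\qquad I_{\beta,\ell}=\sum_jI_{j,\beta,\ell}.$$
By Lemma 1(a), every outcome satisfies
$$\sum_{\beta,a}D_{j,\beta,a}^2\le\frac1{2\eta}\quad\text{for each }j,\qquad\text{and hence}\qquad\sum_{\beta,\ell}I_{\beta,\ell}\le2K^3m.\tag{4}$$

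The first claim bounds the bias that the reweighting puts on a single bit of $q_g$.

**Claim 1.** *Let $h$ be a function of $q_g$ that does not depend on $x_\beta(\ell)$. For both $p=1$ and $p=1/2$,*
$$\big|\mathbb E^*[(-1)^{x_\beta(\ell)}h]\big|\le32K^3\,\mathbb E^*\big[|h|\,I_{\beta,\ell}^{\,p}\big].$$

*Proof.* Condition on all edges. Then condition on all remaining choices that determine $q_1,\dots,q_K$, except for $x=x_\beta(\ell)$ and $z=(z_{\beta,a})_{a\in\pi_\beta^{-1}(\ell)}$. The query $q_g$ does not depend on $z$, so $h$ is now constant. Write $Q=Q_x(z)$.

By Observation 1, each single query $q_j$ has the same distribution for $x=0$ as for $x=1$. Since $\ln Q=\sum_j\ln P_j$, the functions $Q_0$ and $Q_1$ have the same geometric mean. Therefore
$$\big|\mathbb E_{x,z}[(-1)^xQ]\big|=\tfrac12\big|\Delta(Q_0)-\Delta(Q_1)\big|\le\mathbb E_x\,\Delta(Q_x).$$

Flipping one bit of $z_{\beta,a}$ can change only bit $a$ of block $\beta$ in $q_j$. So it lowers $P_j$ by at most $D_{j,\beta,a}\le2D_{j,\beta,a}P_j$, and it lowers $Q$ by at most $2Q\sum_jD_{j,\beta,a}$. By Cauchy–Schwarz and $d\le K$,
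$$\nabla^+Q_x\le2K\,Q_x\sqrt{I_{\beta,\ell}}.$$

The vector $z$ has at most $d|\Sigma_U|\le2^K$ bits, and $\max Q\le3^K\min Q$. The two bounds of Lemma 2 therefore give $\Delta(Q_x)\le32K^3\,\mathbb E_z[Q_xI_{\beta,\ell}^{\,p}]$ for $p=1$ and $p=1/2$, respectively. Multiply by $|h|$, average over the conditioning, and divide by $\mathbb EQ$. ∎

Since $f_g$ is folded, it has mean zero as a function of $x_\beta$ when the rest of $q_g$ is fixed. For each block $\beta$, Lemma 1(b) thus gives a decomposition
$$f_g(q_g)=\sum_\ell(-1)^{x_\beta(\ell)}h_{\beta,\ell},\qquad\sum_\ell h_{\beta,\ell}^2\le4,\tag{5}$$
where $h_{\beta,\ell}$ is a function of $q_g$ that does not depend on $x_\beta(\ell)$.

Call $\ell$ *heavy* in $\beta$ if $|h_{\beta,\ell}|\ge\tau$. A block has at most $4/\tau^2$ heavy labels. Call $\beta$ *$j$-matched* if some heavy $\ell$ has $I_{j,\beta,\ell}\ge\tau^4/K$, and *matched* if it is $j$-matched for some $j$. Let $Z$ be the number of matched blocks.

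**Claim 2.** $\mathbb E^*[Z]\le2K^2$.

*Proof.* Fix $j$ and a set $W$ of $K$ blocks of group $g$. We describe a strategy for the $K$-fold game, whose edges serve as the edges of the blocks in $W$. Using shared randomness, the provers sample all blocks outside $W$. For each $\beta\in W$ they also sample independent uniform strings in $\mathbb F_2^{\Sigma_U}$ and $\mathbb F_2^{\Sigma_V}$. The first prover can now form $q_j$ and the second can form $q_g$. By Observation 1, these two queries and the edges have the same joint distribution as in the experiment.

Independently for each $\beta\in W$, the first prover returns each label $a$ with probability at least $\eta D_{j,\beta,a}^2$, which is possible by (4). The second returns a uniformly random heavy label, or any label if there is none. If $\beta$ is $j$-matched, its edge is satisfied with probability at least $(\tau^2/4)\cdot\eta\tau^4/K=\kappa$. Consequently
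$$\kappa^K\Pr[\text{all blocks of $W$ are $j$-matched}]\le\sigma^K.$$

Let $Z_j$ count the $j$-matched blocks. A union bound over $W$ gives $\Pr[Z_j\ge K]\le(m\sigma/\kappa)^K=4^{-K}$. Since $Q/\mathbb EQ\le3^K$, we obtain $\mathbb E^*[Z_j]\le K+m(3/4)^K\le2K$. Now sum over $j$. ∎

It remains to derive (3). Split each $h_{\beta,\ell}$ into the part where $\ell$ is heavy and the part where it is not. Neither part depends on $x_\beta(\ell)$. Apply Claim 1 with $p=1/2$ to the first part and with $p=1$ to the second. Summing (5) over the $m$ blocks yields
$$m\,\mathbb E^*[f_g(q_g)]\le32K^3\,\mathbb E^*\Big[\tau\sum_{\beta,\ell}I_{\beta,\ell}+\sum_\beta\sum_{\ell\text{ heavy}}|h_{\beta,\ell}|\sqrt{I_{\beta,\ell}}\Big].$$

By (4), the first term in the bracket is at most $2\tau K^3m$. In an unmatched block, every heavy label has $\sqrt{I_{\beta,\ell}}\le\tau^2$ and $|h_{\beta,\ell}|\le h_{\beta,\ell}^2/\tau$. Such a block contributes at most $4\tau$ to the second term. A matched block contributes at most $2(\sum_\ell I_{\beta,\ell})^{1/2}$. By Cauchy–Schwarz and (4), the matched blocks together contribute at most $2\sqrt{2K^3mZ}$. Claim 2 and the concavity of the square root now give
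$$\mathbb E^*[f_g(q_g)]\le32K^3\big(2\tau K^3+4\tau+4K^{5/2}m^{-1/2}\big)=O(K^{-1/2}).$$
This proves (3) for large $K$. ∎

Lemmata 6 and 7 establish the following.

**Theorem 2.** *Given a sufficiently large power of two $K$ and a 3-CNF formula of length at most $2^K$, one can construct a term list of width $K$ in time $2^{K^{O(1)}}$. The list is $8K^{16}$-coverable if the formula is satisfiable, and has value at most $2(5/6)^K$ otherwise.*

## 6 A lower bound in terms of the optimum

Applying the transformation of Section 4 to these term lists gives our main result.

**Theorem 3.** *There are a constant $C$ and a deterministic algorithm with the following properties. Given a 3-CNF formula of sufficiently large length $n$, it outputs in time $2^{(\log n)^C}$ a graph $H$ and its matrix $M_H$ such that:*

- *if the formula is satisfiable, then $\operatorname{br}(M_H)\le\operatorname{ecc}(H)\le(\log n)^C$;*
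- *otherwise, $\operatorname{ecc}(H)\ge\operatorname{br}(M_H)\ge n$.*

*Proof.* Let $K$ be the power of two with $4\log n\le K<8\log n$. Apply Theorem 2, and then Lemma 5 with a suitable $L=K^{O(1)}$. This takes time $2^{K^{O(1)}}$. If the formula is satisfiable, then $\operatorname{ecc}(H)\le9(8K^{16})^2K^8L=K^{O(1)}$. Otherwise, since $5/6<2^{-1/4}$ and $K$ is large,
$$\frac{\omega(H)}{|V(H)|}\le4(5/6)^K+K2^{-K}\le2^{-K/4}\le\frac1n.$$
Proposition 1 completes the proof. ∎

**Corollary 1.** *There is a constant $\delta>0$ for which the following hold.*

*(a) Unless NP ⊆ QP, neither $\delta$-Gap Edge Clique Cover nor $\delta$-Gap Boolean Rank can be solved in quasi-polynomial time. This remains true if the algorithm may ask an NP oracle queries of length $2^{O(k^\delta)}$.*

*(b) Unless 3-SAT can be solved in time $2^{n^{o(1)}}$, neither problem can be solved in time $2^{2^{k^\delta}}$ times a polynomial in the input size.*

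*(c) Unless NP ⊆ QP, no quasi-polynomial algorithm, given a $2^m\times2^m$ Boolean matrix, distinguishes nondeterministic communication complexity at most $\log m$ from at least $m^\delta$.*

*Proof.* Take $\delta=1/(2C)$ and $k=\lceil(\log n)^C\rceil$ in Theorem 3. Then $k^\delta\le2\sqrt{\log n}$, and hence $k\,2^{k^\delta}<n$ for large $n$. So an algorithm for either gap problem decides whether the formula is satisfiable. This proves (b), and also (a) without the oracle.

An oracle query of length $2^{O(\sqrt{\log n})}$ reduces to a 3-CNF formula of length at most $\sqrt n$, for large $n$. We answer it recursively. For some constant $C'\ge1$, the running time satisfies $T(n)\le2^{(\log n)^{C'}}(1+T(\sqrt n))$. Thus $\log T(n)=O((\log n)^{C'})$, which completes (a).

For (c), take $m=k$ and extend $M_H$ by zero rows and columns to order $2^m$. Its Boolean rank is at most $m$ in one case and at least $n\ge2^{m^\delta}$ in the other. ∎

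The oracle in part (a) models preprocessing: it can find an optimal cover of any reduced instance of size $2^{O(k^\delta)}$. So even many such reduced instances do not suffice for a $2^{k^\delta}$-approximation.

As a special case, unless NP ⊆ QP, Edge Clique Cover has no $\alpha$-approximate kernel of polynomial size, in the sense of Lokshtanov et al. [17], for any constant $\alpha$. Indeed, run such a kernel with parameter $\lceil\alpha k\rceil$, solve its output with the oracle, and lift the solution. If $\operatorname{ecc}(G)\le k$, the result is a cover by at most $\alpha k$ cliques, which decides the gap problem for large $k$.

## 7 Conclusions

Assuming NP ⊄ QP, the best size guarantee that a polynomial-time algorithm can give for Edge Clique Cover or Boolean rank, as a function of the optimum $k$, is $2^{k^{\Theta(1)}}$. Assuming P ≠ NP, the best approximation ratio for Edge Clique Cover in terms of the number of vertices is $N^{2-o(1)}$.

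Our constant $\delta$ is small, and the proof does not exclude covers of size $2^{o(k)}$. It would be interesting to know whether the lower bound holds for every $\delta<1$. The reduction also takes quasi-polynomial time, because each query contains polylogarithmically many independent Label Cover vertices. Whether an exponential gap follows from P ≠ NP alone remains open.
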